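# GIBBS MEASURES FOR THE TWO-DIMENSIONAL LONG-RANGE POTTS MODEL

Claude

*Autonomous unpublished manuscript*

> We consider the $q$-state Potts model on $\mathbf Z^2$ with couplings $|x-y|^{-\alpha}$. For every $q$ and every $\alpha>2$ we prove that, at low temperature, all Gibbs measures are translation invariant and exactly $q$ of them are extremal.

## 1. Introduction

In [1] and [17], Aizenman and Higuchi proved that every Gibbs measure of the nearest neighbour Ising model on $\mathbf Z^2$ is a mixture of the two pure phases. The corresponding result for the Potts model was obtained three decades later by Coquille, Duminil-Copin, Ioffe and Velenik [8]. For finite range interactions at low temperature, translation invariance in the plane had been treated by Dobrushin and Shlosman [13].

These results concern finite range models. For couplings $|x-y|^{-\alpha}$, the closest earlier work is that of Coquille, van Enter, Le Ny and Ruszel [9], who showed that Dobrushin's boundary condition does not produce an interface state in the Ising model. Following an idea of Bricmont, Lebowitz and Pfister [4], they bound the cost of shifting that particular boundary condition by one step. Arbitrary boundary conditions are not covered, and for three or more colours the monotonicity of the Ising model is lost as well.

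Our aim is to determine all low temperature Gibbs measures of the long-range Potts model, for every summable exponent. The answer, given in (9.2), is that they are the convex combinations of $q$ translation invariant phases. Our interest is in $q\geq3$, although the proof does not exclude $q=2$. We make no claim about temperatures near the critical one.

We compare an extremal measure with its translate and show that the two are not mutually singular. When $\alpha>3$, the interfaces in a box of side $L$ have total length $O(L)$, so a square chosen at random crosses boundedly many of them. This is enough, as shown in Section 4.

When $\alpha\leq3$ the energy of an interface is superlinear, and the same argument no longer bounds its length. We instead look for a good closed curve by observing the configuration, scale by scale, through Gaussian noise. The noise is chosen so that conditioning on the observations removes the long couplings near the curve and replaces them by a field favouring the local phase. The observations are also too coarse to distinguish a configuration from its translate. The geometric input is that, on large scales, configurations resemble minimal partitions of the plane.

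Several ingredients come from elsewhere. The observations are a Hubbard–Stratonovich transformation, performed along a finite range decomposition of the kind given in [16]; see [2] for this point of view. Section 3 combines disagreement percolation [3] with cluster swapping [21]. The relation between long-range ground states and nonlocal minimal surfaces was studied in [10]. Finally, we choose our curve by the exponential mechanism of [19], and control the resulting bias as is done in adaptive data analysis [14].

## 2. Potts systems

**2.1. Standing Hypothesis.** We fix $q\geq2$ and $\alpha>2$, and put
$$K_{xy}=K(x-y)=\beta|x-y|^{-\alpha}\qquad(x\neq y\in\mathbf Z^2).$$
The inverse temperature $\beta$ is assumed large in terms of $q$ and $\alpha$, so that
$$\varepsilon:=q^2/(e^{\beta/2}-1)$$
is small. Constants $C,c>0$ may depend on $q,\alpha,\beta$, except that those entering the choice of $\beta$ do not depend on $\beta$.

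We identify the colours with the canonical basis $e_1,\dots,e_q$ of $\mathbf R^q$. Open discs are denoted $B(x,r)$, and $\tau$ denotes translation by a unit lattice vector.

**2.2. Definition.** A *Potts system* $(K',h)$ consists of symmetric couplings $0\leq K'\leq K$ and fields $h_x\in\mathbf R^q$. For finite $\Lambda$, the kernel $\gamma_\Lambda(\cdot|\xi)$ gives a configuration $\sigma$ agreeing with $\xi$ off $\Lambda$ a probability proportional to
$$\exp\Big(-\sum_{\{x,y\}\cap\Lambda\neq\emptyset}K'_{xy}1[\sigma_x\neq\sigma_y]+\sum_{x\in\Lambda}h_x\cdot\sigma_x\Big).$$
A *Gibbs measure* is a probability measure having these conditional laws. When no system is mentioned we mean $(K,0)$.

Recall from [15] that Gibbs measures exist, that they are determined as such by their single-site conditional laws, that they are mixtures of extremal ones, and that distinct extremal ones are mutually singular.

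The *overlap* of two probability measures on a finite set of sites $F$ is
$$O_F(\nu,\nu')=\sum_\zeta\min\{\nu(\sigma_F=\zeta),\nu'(\sigma_F=\zeta)\}.$$
It decreases with $F$ and is jointly concave in $(\nu,\nu')$. Singular measures have $\inf_FO_F=0$, whence:

**2.3. Lemma.** *Two extremal Gibbs measures with $\inf_FO_F>0$ coincide.*

We shall use the Edwards–Sokal representation. Each pair $\{x,y\}$ is *marked*, independently, with probability $1-e^{-K'_{xy}}$. It is *open* if it is marked and $\sigma_x=\sigma_y$, and *closed* otherwise. *Clusters* are formed by open pairs. In finite volume, a compatible configuration of spins and pairs has weight
$$e^{\sum h_x\cdot\sigma_x}\prod_{\rm open}(e^{K'_{xy}}-1).$$

Nearest neighbour pairs will be called *edges*, and a *circuit* of edges means a circuit of their duals. The above weights give:

**2.4. Lemma.** *Suppose that $h=0$, that $K'\geq\beta/2$ on edges, and that the boundary condition is constant. Then, given the states of all other pairs, an edge is closed with probability at most $\varepsilon$.*

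## 3. Disagreement and translation invariant measures

Fix an integer $D\geq2$. If $\alpha>3$ we require that $\sum_{|v|\geq D}\|v\|_1|v|^{-\alpha}\leq1/4$. In speaking of *components* of a set of edges, we regard edges within distance $D+2$ as adjacent.

**3.1. Definition.** A random set $\mathcal C$ of edges is *sparse* if its components are finite and, for all distinct finite sets $E_1,\dots,E_k$, the probability that they are all components of $\mathcal C$ is at most $\varepsilon^{\sum|E_j|}$.

**3.2. Lemma.** *There are decreasing functions $g_R$, $1\leq R\leq\infty$, tending to zero, with $g_R(d)\leq e^{-d/R}$, and with $\sum_dg_\infty(d)<\infty$ if $\alpha>3$, such that the following holds.*

*Let $V$ be finite and let $(\sigma,\mathcal C)$ and $(\sigma',\mathcal C')$ be independent. Suppose that:*

(i) *given their values off $V$, both $\sigma$ and $\sigma'$ are distributed by the kernel $\gamma_V$ of one Potts system,*

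(ii) *$\mathcal C$ and $\mathcal C'$ are sparse,*

(iii) *off an event of probability $\delta$, every $x\in V$ with $\sigma_x\neq\sigma'_x$ is surrounded by a circuit of $\mathcal C$ or of $\mathcal C'$.*

*Let $F\subseteq V$. For $x\in F$, suppose that the sites of $B(x,d_x)$ lie in $V$, and that the pairs with $K'>0$ meeting this disc have length at most $R_x$. Then the laws of $\sigma$ and $\sigma'$ satisfy*
$$1-O_F\leq\delta+\sum_{x\in F}g_{R_x}(d_x).$$

*Proof.* For a pair $\{x,y\}$ meeting $V$ let
$$a=\exp\big(-K'_{xy}(1[\sigma_x\neq\sigma_y]+1[\sigma'_x\neq\sigma'_y])\big),$$
and let $a^*$ be the same expression with $\sigma_y,\sigma'_y$ exchanged. Independently for each pair, *link* $x$ to $y$ with probability $1-\min(a,a^*)/a$. This is at most $2K_{xy}$, and it vanishes unless $\sigma$ and $\sigma'$ disagree at both ends.

The weight $\min(a,a^*)$ of an unlinked pair is unchanged by exchanging $\sigma$ and $\sigma'$ at either end. The weight of a linked pair is unchanged by exchanging them at both ends. So, on the event that the set of sites linked to $F$ by a path lies in $V$, exchanging $\sigma$ and $\sigma'$ on that set preserves the measure. Thus $1-O_F$ is at most the probability that a self-avoiding path of links leads from some $x\in F$ out of $B(x,d_x)$.

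Stop such a path at its first exit, and assume the conclusion of (iii). Choose a component $E_1$, of $\mathcal C$ or of $\mathcal C'$, surrounding $x$. Go to the last site before the exit which $E_1$ surrounds, follow the next link, and repeat. This produces a chain of distinct components and distinct links.

There are at most $C^n$ possible components with $n$ edges surrounding a given site, and necessarily $n\geq4$. Each surrounds at most $n^2$ sites, all within distance $Cn$ of one another. Hence the probability of a chain is at most
$$g_R(d):=\sum_{k\geq1}\varpi_R^{*k}\big([d,\infty)\big),\qquad \varpi_R=\sum_{n\geq4}\ \sum_{0<|v|\leq R}4n^2(C\varepsilon)^nK(v)\,\delta_{Cn+|v|},$$
with $R=R_x$ and $d=d_x$. For large $\beta$ one has $\int e^{t/R}\,d\varpi_R(t)\leq1/2$ for all $R$, which gives $g_R(d)\leq e^{-d/R}$ and $g_\infty(d)\to0$. If $\alpha>3$, then $\varpi_\infty$ has a first moment, so $g_\infty$ is summable. $\square$

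**3.3. Proposition.** *Every translation invariant extremal Gibbs measure gives some colour a probability greater than $1/2$ at the origin. For each colour there is at most one such measure.*

*Proof.* Let $\mu$ be such a measure and $E$ a finite set of edges. In a box of side $L$ with constant boundary condition, (2.4) shows that the frequency of entirely closed sets, in a periodic family of disjoint translates of $E$, exceeds $\varepsilon^{|E|}+\eta$ with probability at most $e^{-c(\eta,E)L^2}$. Changing the boundary condition multiplies probabilities by at most $e^{o(L^2)}$. By translation invariance,
$$\mu(E\hbox{ is closed})\leq\varepsilon^{|E|}.$$

The set of closed edges is therefore sparse. By Peierls' argument the open edges have a unique infinite component, which contains the origin with probability greater than $1/2$, and every site outside it is surrounded by a closed circuit. By ergodicity the colour of this component is not random. For two measures with the same colour, (3.2) applies with $\delta=0$ and $V$ arbitrarily large, giving $O_F=1$ for all $F$. $\square$

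It remains to show that every extremal Gibbs measure is translation invariant.

## 4. The case $\alpha>3$

▶ In this section $\alpha>3$ and $\mu$ is a Gibbs measure.

Divide $\mathbf Z^2$ into $D\times D$ blocks, each regarded as adjacent to the eight around it. A block is *good* if $\sigma$ is constant on the union of the block and its neighbours, and *bad* otherwise.

Given a large $L$, let $\Lambda$ be a square of blocks, centred at the origin, of side about $L^2$. Declare bad also every block which is outside $\Lambda$ or adjacent to one outside. Let $S$ be the unbounded connected set of bad blocks. Let $\Xi$ consist of $S$ and the spins in the blocks within two steps of $S$, and let $U$ be the set of remaining sites. The spins in $\Xi$ determine $S$, so $\mu(\cdot|\Xi)$ is given by $\gamma_U$.

In each component of the complement of $S$, the blocks adjacent to $S$ form a connected set [22]. They are good, so they share one colour. We call it $\chi_x$ for every site $x$ of that component. Every site outside $U$ at distance less than $D$ from $x\in U$ has colour $\chi_x$.

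**4.1. Lemma.** *Under $\mu(\cdot|\Xi)$ there is a sparse set $\mathcal C$ whose circuits surround every $x\in U$ with $\sigma_x\neq\chi_x$.*

*Proof.* Call $x\in U$ *loose* if no path of open edges joins it to $U^c$. The other sites of $U$ have colour $\chi$. Let $\mathcal C$ be the set of edges with exactly one loose end. These edges are closed. The sites which are not loose form a connected set, so each nearest neighbour component of the loose sites is bounded by a single circuit.

Suppose that $E_1,\dots,E_k$ are components of $\mathcal C$, with union $E$. Then $E$ is the edge boundary of a set $H\subseteq U$, determined by $E$, and all sites outside $H$ at distance less than $D$ from $H$ have colour $\chi$.

Condition on any spins off $H$ with this property. Split $H$ according to the value of $\chi$, and delete the couplings of length at least $D$ joining each part to its complement. A set with $n$ boundary edges contains at most $n\|v\|_1$ sites $x$ with $x+v$ outside it, so the deleted couplings add up to at most $\beta|E|/4$. The parts are now independent and each has a constant boundary condition. The argument of (2.4), with edges of strength $\beta$, bounds the original probability that $E$ is closed by
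$$\Big(e^{\beta/4}\,{q\over e^\beta-1}\Big)^{|E|}\leq\varepsilon^{|E|}.\qquad\square$$

Put $V=U\cap\tau U$ and $d(x)={\rm dist}(x,V^c)$.

**4.2. Lemma.** *For $L\leq r\leq L^2/16$ and $t\geq0$, the expected number of $x\in B(0,r)$ with $d(x)\leq t$ is at most $Cr(t+1)$.*

*Proof.* Let $Q$ be a square of blocks of side about $8r$ centred at the origin. Let $N_r$ count the blocks of its outer ring, together with the bad blocks of $Q$ joined to that ring by bad blocks. There are at most $C^{n+r}$ possible such sets of $n$ blocks.

Every bad block has a closed edge nearby. So, with a constant boundary condition on $Q$, each possible set has probability at most $(C\varepsilon)^{(n-Cr)/25}$. The couplings leaving $Q$ add up to $O(r)$, and hence any other boundary condition multiplies this by at most $e^{Cr}$. It follows that $\mathbf EN_r\leq Cr$.

For $t\leq r$, the sites being counted lie within $t+C$ of this connected set of $N_r$ blocks, so there are at most $C(t+1)N_r$ of them. For $t>r$ the claim is trivial. $\square$

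**4.3. Theorem.** *If $\alpha>3$, every extremal Gibbs measure is translation invariant.*

*Proof.* Given $\Xi$, draw two independent samples from $\mu(\cdot|\Xi)$. Let $\sigma$ be the first and $\sigma'$ the translate of the second. Their unconditional laws are $\mu$ and $\tau\mu$. Since $\chi=\tau\chi$ on $V$, Lemma (4.1) shows that (3.2) applies conditionally on $\Xi$, with $\delta=0$.

Choose an integer $s$ uniformly in $[L,2L]$, and call a pair *cut* if exactly one of its ends is in $[-s,s]^2$. Let $Z_s$ be the list of open cut pairs and their colours. The conditional law of the spins in $[-s,s]^2$, given $Z_s$, is the same for all Gibbs measures. It is therefore enough to bound from below the overlap between the two laws of $(s,Z_s)$.

Let $\kappa_s(x)$ be the total coupling of the cut pairs containing $x$. Its mean over $s$ is at most $C/L$ for all $x$, and at most $CL^2|x|^{-\alpha}$ for $|x|\geq4L$. Summing (4.2) over dyadic $r$, and using the last bound alone for $|x|>L^2/16$, we obtain
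$$\mathbf E\sum_{d(x)\leq t}\kappa_s(x)\leq C(t+1).$$
Since $g_\infty$ is decreasing and summable, summation by parts gives a $t_0$, independent of $L$, such that
$$\mathbf E\sum_{d(x)>t_0}\kappa_s(x)g_\infty(d(x))\leq1/8.$$

With probability at least $1/2$, the choice of $(\Xi,s)$ makes this last sum at most $1/2$ and makes $\sum_{d(x)\leq t_0}\kappa_s(x)$ at most $C':=4C(t_0+1)$. Fix such a choice, and use the same marks on the cut pairs for $\sigma$ and $\sigma'$.

With probability at least $e^{-C'}$, no cut pair having an end with $d(x)\leq t_0$ is marked. In that case $Z_s$ is determined by the spins on the set $F$ of ends of marked cut pairs. By (3.2), the mean of $1-O_F$ over the remaining marks is at most $1/2$. Concavity now gives $O_{[-L,L]^2}(\mu,\tau\mu)\geq e^{-C'}/4$, and (2.3) applies. $\square$

## 5. Minimal partitions

▶ From now until (9.1) we assume that $2<\alpha\leq3$. We put $a_r=r^{4-\alpha}$ if $\alpha<3$, and $a_r=r\log r$ if $\alpha=3$.

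Let $\mathcal K$ be the set of measurable maps from $\mathbf R^2$ to the convex hull of the colours. It is compact in the weak* topology. A configuration defines elements of $\mathcal K$ by
$$\sigma^{p,r}(z)=\sigma_{\lfloor p+rz\rfloor}.$$
For an open square $\Omega$ and $\delta>0$, define
$$\mathcal E_\delta(u;\Omega)=\iint_{|z-w|>\delta,\ \{z,w\}\cap\Omega\neq\emptyset}{1-u(z)\cdot u(w)\over|z-w|^\alpha}\,dz\,dw\qquad(\alpha<3),$$
$$\mathcal E_\delta(u;\Omega)={1\over\log2}\iint_{\delta<|z-w|<2\delta,\ z,w\in\Omega}{1-u(z)\cdot u(w)\over|z-w|^3}\,dz\,dw\qquad(\alpha=3).$$
These functions are continuous on $\mathcal K$, because their kernels are integrable. Let $\mathcal E_0$ be their limit as $\delta\to0$.

If $\mathcal E_0(u;\Omega)$ is finite for all $\Omega$, then $u$ is a *partition*, meaning that its values are colours almost everywhere. For a partition, $\mathcal E_0$ is a constant multiple of the sum of the perimeters of the *chambers* $\{u=e_j\}$. The perimeter is the fractional one of order $\alpha-2$ when $\alpha<3$, and the usual one when $\alpha=3$ [11].

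**5.1. Definition.** We denote by $\mathcal F$ the set of those $u$ such that, for every $\Omega$, the energy $\mathcal E_0(u;\Omega)$ is finite and cannot be lowered by changing $u$ on a compact subset of $\Omega$.

We need the following known facts about these locally minimal partitions.

**5.2. Theorem.**

(i) *$\mathcal F$ is compact, and invariant under translations and dilations.*

(ii) *There is $c>0$ such that a chamber of $u\in\mathcal F$ having area at most $cr^2$ in $B(z,r)$ has area zero in $B(z,r/2)$.*

(iii) *If $u\in\mathcal F$ and $t_n\to0$, every limit of $u(z+t_n\,\cdot)$ is invariant under dilations.*

(iv) *If $u\in\mathcal F$ has at most two non-null chambers, it is constant or its chambers are half-planes.*

For $\alpha<3$, items (i)–(iii) are the compactness theorem, the infiltration lemma and the blow-up theorem of [7, Section 3], which extend [5] to partitions; see [6] for local minimizers. Item (iv) is due to Savin and Valdinoci [20]. For $\alpha=3$ see [18, Parts III and IV]. Energies are locally bounded on $\mathcal F$, so weak* convergence agrees there with the $L^1_{\rm loc}$ convergence used in these references.

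**5.3. Corollary.** *For $u\in\mathcal F$, let $T(u)$ be the set of points every neighbourhood of which meets three chambers in positive area. Then $T(u)$ has no accumulation point.*

*Proof.* The set is closed. By (5.2.ii), if $u_n\to u$ in $\mathcal F$ and $T(u_n)\ni z_n\to z$, then $z\in T(u)$. Blowing up at an accumulation point thus gives a dilation invariant $u'\in\mathcal F$ with a unit vector $e\in T(u')$. A blow-up $u''$ of $u'$ at $e$ is invariant under dilations and under translations along $e$. It is therefore constant on each of two complementary half-planes, contradicting $0\in T(u'')$. $\square$

We next relate $\mathcal F$ to the model. Write
$$H_\Lambda(\zeta)=\sum_{\{x,y\}\cap\Lambda\neq\emptyset}|x-y|^{-\alpha}1[\zeta_x\neq\zeta_y],$$
and let $H^{\min}_\Lambda(\xi)$ be its minimum over the $\zeta$ agreeing with $\xi$ off $\Lambda$.

**5.4. Lemma.** *Let $\Omega$ be centred at the origin and let $\delta,\eta'>0$. For all large $\beta$, and then all large $r$, every lattice square $\Lambda$ with $r\Omega\cap\mathbf Z^2\subseteq\Lambda\subseteq2r\Omega$ and every $\xi$ satisfy*
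$$\gamma_\Lambda\Big(\tfrac12\mathcal E_\delta(\sigma^{0,r};\Omega)>a_r^{-1}H^{\min}_\Lambda(\xi)+\eta'\ \Big|\ \xi\Big)\leq e^{-ca_r}.$$

*Proof.* Taking $\zeta$ constant on $\Lambda$ shows that $H_\Lambda^{\min}\leq Ca_r$. Let $Z^\xi$ be the sum of the weights in (2.2), and $Z^1$ its value for a constant boundary condition.

Given $\zeta$, delete the couplings between sites where $\zeta$ differs. Permuting colours on each level set of $\zeta$, we see that the two partition functions become equal. Deleting couplings increases $Z^1$, and it increases $Z^\xi$ by a factor at most $e^{\beta H_\Lambda(\zeta)}$. Hence
$$Z^\xi\geq e^{-\beta H^{\min}_\Lambda(\xi)}Z^1.\tag{5.4.1}$$

Let $\eta>0$ be small and $\ell=\lceil\log^3r\rceil$. Divide $\Lambda$ into a grid of rectangles with sides between $\ell$ and $2\ell$, and let $\omega$ record the states of the edges inside these rectangles. A rectangle is *good* if $\omega$ has a component containing a fraction $1-\eta$ of its sites. We call this component its *core*.

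By (2.4) and the Peierls estimate of [12, Theorem 1.1], for large $\beta$ and a constant boundary condition, $n$ given rectangles are all bad with probability at most $e^{-c\ell n}$. So there are fewer than $n_0=a_r/\log^2r$ bad rectangles, except with probability $e^{-ca_r\log r}$. The same holds for $\xi$, since changing the boundary condition costs at most $e^{Ca_r}$. We consider only such $\omega$.

Define $\chi$ to be the colour of the core on each good rectangle, $e_1$ on each bad one, and $\xi$ off $\Lambda$. Let $G$ be the union of $\Lambda^c$ and the cores, and put
$$J(\omega,\chi)=\sum_{\{x,y\}\subseteq G,\ \{x,y\}\cap\Lambda\neq\emptyset}K_{xy}1[\chi_x\neq\chi_y].$$

We claim that the contribution of $(\omega,\chi)$ to $Z^\xi$ is at most $e^{-J}$ times the contribution of $\omega$ to $Z^1$. To see this, take the pairs which are neither recorded in $\omega$ nor contained in $G$, and expand the factor of each as $e^{-K_{xy}}+(1-e^{-K_{xy}})1[\sigma_x=\sigma_y]$. In each term, the number of compatible colourings is either zero or the number obtained when all of $G$ has colour $e_1$. This proves the claim.

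Given $\omega$, there are at most $(Cr^2)^{n+4n_0+1}$ choices of $\chi$ in which $n$ pairs of adjacent good rectangles differ. Each has $J\geq cn\ell$. Hence $\sum_\chi e^{-\eta J}\leq e^{o(a_r)}$. Together with the claim and (5.4.1), this shows that, except with probability $e^{-ca_r}$,
$$(1-\eta)J\leq\beta H_\Lambda^{\min}(\xi)+\beta\eta a_r.$$

It now suffices to prove that
$$J\geq\tfrac12\beta a_r\big(\mathcal E_\delta(\sigma^{0,r};\Omega)-C_\delta\eta-o(1)\big),\tag{5.4.2}$$
with $C_\delta$ independent of $\beta$, and then to take $\eta$ small. On $G$ we have $\sigma=\chi$, and $G$ misses at most a fraction $\eta+o(1)$ of $\Lambda$. This gives (5.4.2) when $\alpha<3$.

Let $\alpha=3$. Between rectangles at distance at least $\ell^3$ the coupling is constant up to a factor $1+o(1)$. Pairs of that length meeting bad rectangles contribute $O(n_0/\ell)$. Therefore
$$J\geq(1-3\eta)\sum_{\{x,y\}\subseteq\Lambda,\ |x-y|\geq\ell^3}K_{xy}1[\chi_x\neq\chi_y]-o(a_r).$$
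If a partition $u$ differs at $z$ and $w$, its value at their midpoint differs from one of the two. This gives $\mathcal E_{\delta/2}(u;\Omega)\geq\mathcal E_\delta(u;\Omega)$. Summing over the $(1-o(1))\log_2r$ dyadic ranges of distances between $2\ell^3$ and $2\delta r$, we get (5.4.2) with $\chi$ in place of $\sigma$. Replacing $\chi$ by $\sigma$ changes $\mathcal E_\delta$ by at most $C_\delta\eta+o(1)$. $\square$

**5.5. Proposition.** *Let $\mathcal N$ be a neighbourhood of $\mathcal F$. There is $M$ such that, for all large $\beta$, all large $r_0\leq r_1$, all $p\in\mathbf R^2$ and all $\xi$, the event*
$$\sigma^{z,r}\in\mathcal N\quad\hbox{for all }z\in B(p,r_1),\ r\in[r_0,r_1]$$
*has $\gamma_{B(p,Mr_1)}(\cdot|\xi)$-probability at least $1-Cr_1^3e^{-r_0}$.*

*Proof.* Fix $u\notin\mathcal F$. We claim that there are a square $\Omega$, a number $m<\frac12\mathcal E_0(u;\Omega)$ and a neighbourhood $\mathcal V$ of $u$ with the following property: if $r$ is large and $\sigma^{0,r}\in\mathcal V$, then $H_\Lambda^{\min}(\sigma)\leq ma_r$ for some $\Lambda$ as in (5.4).

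This is clear if some $\mathcal E_0(u;\Omega)$ is infinite. Otherwise let $v$ be a competitor of lower energy in $\Omega$. Let $\zeta_x=v((x+U_x)/r)$, with the $U_x$ independent and uniform in the unit square. We use $\zeta$ on $\Lambda$ and $\sigma$ elsewhere.

If $\alpha<3$, take $\Lambda=r\Omega\cap\mathbf Z^2$. By dominated convergence, the mean of $2a_r^{-1}H_\Lambda$ is at most $o(1)$ plus the energy of the map equal to $v$ on $\Omega$ and to $\sigma^{0,r}$ elsewhere. The kernel is integrable on $\Omega\times\Omega^c$, so this energy is close to $\mathcal E_0(v;\Omega)$ when $\mathcal V$ is small.

If $\alpha=3$, we may assume that $\partial\Omega$ carries no perimeter. Choose slightly larger concentric squares $\Omega\Subset\Omega'\Subset\Omega''$ with $\mathcal E_0(v;\Omega'')<\mathcal E_0(u;\Omega)$. For $\Lambda$ between $r\Omega$ and $r\Omega'$, summing over dyadic ranges of distances gives
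$$\mathbf EH_\Lambda(\zeta)\leq\tfrac12a_r\big(\mathcal E_0(v;\Omega'')+o(1)\big).$$
Replacing $\zeta$ by $\sigma$ off $\Lambda$ adds at most
$$O(r)+C\sum_{y\in r\Omega''\setminus\Lambda}{1[\sigma_y\neq\zeta_y]\over{\rm dist}(y,\Lambda)}.$$
The mean of this quantity, over $\zeta$ and over the concentric choices of $\Lambda$, is at most $Ca_r(\|\sigma^{0,r}-u\|_{L^1(\Omega'')}+o(1))$. Since $u$ is a partition, this norm is small when $\mathcal V$ is small. The claim follows.

Choose $\delta$ and $\eta'$, and shrink $\mathcal V$, so that $\frac12\mathcal E_\delta>m+\eta'$ on $\mathcal V$. Apply (5.4) to the $O(r)$ squares in question. For $\beta$, $M$ and $r$ large, we find that $\gamma_{B(0,Mr)}(\sigma^{0,r}\in\mathcal V|\xi)\leq e^{-ca_r}$.

Now take an open $\mathcal N'\supseteq\mathcal F$ whose closure lies in the interior of $\mathcal N$. Finitely many sets $\mathcal V$ cover $\mathcal K\setminus\mathcal N'$. Since $a_r/r\to\infty$, we have $\sigma^{0,r}\in\mathcal N'$ except with probability $e^{-r}$. Take a union bound over integer centres and scales. Intermediate ones are covered because translations and dilations act continuously on $\mathcal K$. $\square$

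## 6. Regular configurations

Fix a smooth radial function $\varphi$ of integral one, positive on $B(0,1)$ and zero elsewhere. For $u\in\mathcal K$ put
$$m_r(z)=\int\varphi(w)u(z+rw)\,dw,\qquad\Phi(t)=\int_{w_1<t}\varphi(w)\,dw.$$
We apply the following notions to a configuration by taking $u=\sigma^{0,1}$.

By (5.2.ii) we may fix $\eta_0>0$ such that, if $u\in\mathcal F$ and the $j$-th coordinate of $m_1(0)$ is at most $2\eta_0$, then the $j$-th chamber is null in $B(0,3/4)$. We also require that
$$\eta_0\leq1/(4q),\qquad6\eta_0\leq\Phi(1/100)-1/2,\qquad2\eta_0\leq1-\Phi(1/2).$$

**6.1. Definition.** A colour is *absent* at $(z,r)$ if its coordinate in $m_r(z)$ is at most $\eta_0$, and *present* otherwise. We call $u$ *flat* at $(p,\rho)$ if there are colours $i\neq j$ and a function $d$, either affine with $|\nabla d|=1$ or identically $+\infty$, such that
$$\big\|m_r(z)-\Phi(d(z)/r)e_i-\Phi(-d(z)/r)e_j\big\|_\infty\leq\eta_0$$
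for all $z\in B(p,100\rho)$ and $r\in[\rho/100,\rho]$.

**6.2. Lemma.** *There are $A\geq100$, a neighbourhood $\mathcal N$ of $\mathcal F$, and a finite list of pairs $(t,\lambda)$, with $t\in[1,2]$ and $\lambda\leq1/100$ a power of two, such that every $u\in\mathcal N$ satisfies:*

(i) *a colour absent at $(0,1)$ is absent at $(z,r)$, for $|z|\leq1/4$ and $r\in[1/4,1/2]$,*

(ii) *if at most two colours are present at $(0,A)$, then $u$ is flat at $(0,1)$,*

(iii) *for some $(t,\lambda)$ in the list, at most two colours are present at $(z,A\lambda)$ whenever $|z|=t$.*

*Proof.* First let $u\in\mathcal F$. Then (i) holds even if absence means a coordinate at most $2\eta_0$ in the hypothesis and zero in the conclusion.

For large $A$, item (ii) holds with threshold $2\eta_0$ in the hypothesis and error $\eta_0/2$ in the conclusion. Indeed, counterexamples with $A\to\infty$ would have a limit in $\mathcal F$ with at most two chambers, contradicting (5.2.iv).

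By (5.3), some circle $|z|=t$ avoids $T(u)$. So (iii) holds for small $\lambda$, with the other coordinates vanishing.

Each property thus persists in a neighbourhood of $u$. Let $\mathcal N$ be the union of finitely many such neighbourhoods covering $\mathcal F$. $\square$

▶ We fix this $\mathcal N$, and take $\beta$ large enough for (5.5). We call $\sigma$ *regular* at $(z,r)$ if $\sigma^{z,r}\in\mathcal N$.

## 7. Barriers

Fix $\theta$ with $2/\alpha<\theta<1$, and put
$$\rho_k=2^k,\qquad R_k=2^{\theta k}.$$

We first show that a field eliminates clusters of the wrong colour coming from outside.

**7.1. Lemma.** *Let $(K',h)$ be a Potts system, $x_0$ a site and $B=B(x_0,\varrho)$. Suppose that $h_x(i)\geq h_x(j)+h_0$ for all $x\in B$ and $j\neq i$, where $h_0>0$. Suppose also that the pairs with $K'>0$ meeting $B$ have length at most $R$. Put $\kappa=\sum_{0<|v|\leq R}K(v)|v|$. Then, under any Gibbs measure,*
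$$\mathbf P\big(\sigma_{x_0}\neq e_i,\hbox{ and the cluster of $x_0$ leaves }B\big)\leq C\varrho^2\exp\Big(-{\varrho\over R+e\kappa/h_0}\Big).$$

*Proof.* Condition on the spins off $B$. Let $Y$ be the set of sites of $B$ joined by an open path to a site outside $B$ of colour other than $e_i$. Write $B_s=B(x_0,s)$ and $f(s)=\mathbf E|Y\cap B_s|$.

For $s\leq\varrho-R$, let $Y_s$ be the set of sites for which this path can be chosen to avoid $B_s$. Condition on $Y_s$ and its colours. The remaining system sees boundary colours other than $e_i$ only through the pairs from $Y_s$ to $B_s$. Let $X_s$ be their total coupling.

Recolour $Y_s$ and $Y\setminus Y_s$ with $e_i$. This maps the configurations of the remaining system injectively to those with constant boundary condition, and it multiplies their weights by at least $e^{h_0|Y\setminus Y_s|}$. The two partition functions have ratio at most $e^{X_s}$. By Jensen's inequality,
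$$h_0f(s)\leq\mathbf EX_s\leq\sum_{x\notin B_s,\ z\in B_s}K'_{xz}\,\mathbf P(x\in Y).$$

Integrate over $s\in[t,t+a]$, where $a=e\kappa/h_0$. A given pair contributes on an interval of length at most $|x-z|$. Hence $f(t)\leq e^{-1}f(t+a+R)$ whenever $t+a+R\leq\varrho$. Iterating from $t=1$ finishes the proof. $\square$

**7.2. Definition.** Let $k_0<N$ be integers and $C_0,c_0>0$. A *barrier* around $B(0,L/2)$, for a Potts system with $K'\geq\beta/2$ on edges, is a closed curve $\Gamma=\bigcup_{k_0\leq k\leq N}\Gamma_k$ which avoids that disc, has nonzero winding number around it, and satisfies:

(i) $\Gamma_k$ is covered by $C_0$ discs of radius $\rho_k$,

(ii) if $w\in\Gamma_k$, $K'_{xy}>0$ and the segment $[x,y]$ meets $B(w,\rho_k/32)$, then $|x-y|\leq2R_k$,

(iii) if $w\in\Gamma_k$ and $k>k_0$, there is a colour $i$ such that $h_x(i)\geq h_x(j)+c_0R_k^{2-\alpha}$ for all $j\neq i$ and $x\in B(w,\rho_k/32)$.

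Note that nothing is assumed about the field near $\Gamma_{k_0}$. This is where interfaces will cross the curve.

**7.3. Proposition.** *If $k_0$ is large in terms of $C_0$ and $c_0$, there is $c_1>0$, independent of $N$ and $L$, such that any two Gibbs measures of a system with a barrier have overlap at least $c_1$ on $B(0,L/2)$.*

*Proof.* Let $\Lambda$ be the finite set of sites in the component of $\mathbf R^2\setminus\Gamma$ containing the origin. A site outside $\Lambda$ which is coupled to $\Lambda$ lies within $2R_k$ of some $\Gamma_k$. Let $F_0$ consist of those such sites for which one may take $k=k_0$, and let $F$ consist of the others. The size of $F_0$ is bounded independently of $N$.

Write $\varrho_k=\rho_k/32$. For $k>k_0$ and $w\in\Gamma_k$, call the colour in (7.2.iii) *dominant* on $B(w,\varrho_k)$. Let $\mathcal G$ be the event that, for all such $k$ and $w$, every $x\in B(w,\varrho_k/2)$ of non-dominant colour has its cluster inside $B(x,\varrho_k/8)$.

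In (7.1) we have $R=2R_k$ and $\kappa/h_0\leq CR_k\log R_k$. So, under any Gibbs measure,
$$\mathbf P(\mathcal G^c)\leq\sum_{k>k_0}C\rho_k^4\exp\Big(-{c\rho_k\over R_k\log R_k}\Big),$$
which tends to zero as $k_0\to\infty$.

On $\mathcal G$, let $\mathcal C$ consist of the closed edges contained in one of the discs $B(w,\varrho_k/2)$. Off $\mathcal G$, let $\mathcal C$ be empty. We claim that $\mathcal C$ is sparse. If a given set $E$ lies in $\mathcal C$, give the dominant colour to all clusters of ends of $E$, and then open $E$. The recoloured clusters lie where the field favours their new colour, so the weight is multiplied by at least $(e^{\beta/2}-1)^{|E|}$. The map is at most $q^{2|E|}$-to-one, whence $\mathbf P(E\subseteq\mathcal C)\leq\varepsilon^{|E|}$.

Let $V$ be the set of sites in the discs $B(w,\varrho_k/4)$. On $\mathcal G$, each site of $V$ of non-dominant colour is surrounded by a circuit of $\mathcal C$. Lemma (3.2), applied to independent samples of two Gibbs measures, therefore gives
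$$1-O_F\leq2\sup\mathbf P(\mathcal G^c)+\sum_{k>k_0}C\rho_k^2e^{-\varrho_k/(16R_k)}\leq1/2.$$

So the measures may be coupled to agree on $F$ with probability at least $1/2$. When they agree there, the two kernels $\gamma_\Lambda$ have ratio at least $e^{-C|F_0|}$. We may take $c_1=\frac12e^{-C|F_0|}$. $\square$

## 8. Observing a configuration

By rotation invariance and scaling, there is $b>0$ such that
$$K_{xy}=b\int_0^\infty\int_{\mathbf R^2}\varphi\Big({x-z\over r}\Big)\varphi\Big({y-z\over r}\Big)\,dz\,{dr\over r^{\alpha+3}}\qquad(x\neq y).$$
Given a bounded *window* $W_k\subseteq\mathbf R^2$, let $K^k_{xy}$ be the same integral restricted to $r\in[R_k,R_{k+1})$ and $z\in W_k$. We now allow $x=y$. This is a positive semidefinite matrix of finite support.

Let $g^k$ be a centred Gaussian field whose $q$ coordinates are independent, each with covariance $K^k$. We realize all the $g^k$, for all windows, as integrals against one white noise in $(z,r)$, independent of $\sigma$. The *observation of level $k$* is
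$$h^k=K^k\sigma+g^k.$$

Put $w_k=b\int_{R_k}^{R_{k+1}}r^{1-\alpha}dr$, a constant multiple of $R_k^{2-\alpha}$. Then $K^k_{xx}\leq CR_k^{-\alpha}$, $\sum_yK^k_{xy}\leq Cw_k$, and
$$(K^k\sigma)_x=b\int_{R_k}^{R_{k+1}}\int_{W_k}r^{-2}\varphi\Big({x-z\over r}\Big)\big(m_r(z)+O(1/r)\big)\,dz\,r^{1-\alpha}dr.\tag{8.1}$$

Fix a finite set $G\subseteq B(0,1/50)$ so fine that every line meeting the closed disc of radius $1/100$ passes at some distance $s$ from $G$ with $\Phi(2s)\leq1/2+\eta_0$.

**8.2. Definition.** Suppose we are given $k_0<N$, a number $\lambda$ from (6.2), and a list of *starting points* $p_N\in B(0,5L/2)$, where $L=\rho_N/\lambda$. The *transcript* $T$ of $\sigma$ consists of the following observations and points.

(i) For $k\geq N$, observe $h^k$ with $W_k=B(0,3\rho_k/\lambda)$.

(ii) Suppose that $h^k$ has been observed, where $k_0<k\leq N$. Let $X_k(z)$ be the largest coordinate of
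$$w_k^{-1}\rho_{k-1}^{-2}\sum_x\varphi\Big({x-z\over\rho_{k-1}}\Big)h^k_x.$$
Independently for each current point $p_k$, choose its successor $p_{k-1}\in p_k+\rho_kG$ with probability proportional to $e^{-kX_k(p_{k-1})}$.

(iii) Observe $h^{k-1}$, taking for $W_{k-1}$ the union of the discs $B(p_{k-1},2\rho_{k-1})$.

Finally put $K^T=K-\sum_{k\geq k_0}K^k$, off the diagonal, and $h^T=\sum_{k\geq k_0}h^k$.

The last series converges almost surely at each site. Moreover $0\leq K^T\leq K$, and $K^T\geq\beta/2$ on edges when $k_0$ is large. The number of starting points will be bounded independently of $N$, and constants may depend on that bound.

**8.3. Lemma.** *If the law of $\sigma$ is a Gibbs measure, then its conditional law given $T$ is almost surely a Gibbs measure for $(K^T,h^T)$.*

*Proof.* Let $Q_\sigma$ be the law of $T$ given $\sigma$, and let $\tilde\sigma$ differ from $\sigma$ only at $x$. The probabilities in (8.2.ii) depend only on the transcript, so they cancel in the ratio of densities. The Cameron–Martin formula, which applies because $\sum_kK^k_{xx}<\infty$, gives
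$${dQ_{\tilde\sigma}\over dQ_\sigma}(T)=\exp\Big((\tilde\sigma_x-\sigma_x)\cdot\sum_k\Big(h^k_x-\sum_{y\neq x}K^k_{xy}\sigma_y\Big)\Big).$$
By Bayes' rule, the law of $\sigma_x$ given $T$ and the other spins is proportional to
$$\exp\Big(\sigma_x\cdot\Big(h^T_x+\sum_{y\neq x}K^T_{xy}\sigma_y\Big)\Big).\qquad\square$$

**8.4. Lemma.** *The relative entropy of $Q_\sigma$ with respect to $Q_{\tau\sigma}$ is bounded, uniformly in $\sigma$, $k_0$ and $N$.*

*Proof.* Summation by parts gives $\big|\sum_x\varphi((x-z)/r)(\sigma-\tau\sigma)_x\big|\leq Cr$. Given the earlier steps, level $k$ therefore contributes
$$\tfrac12\big\langle\sigma-\tau\sigma,K^k(\sigma-\tau\sigma)\big\rangle\leq C|W_k|R_k^{-\alpha}\leq C2^{(2-\theta\alpha)k}.$$
The choices of points contribute nothing, and $\theta\alpha>2$. $\square$

The points $p_k$ depend on $\sigma$, so we must check that they are not drawn towards irregular places. Let $\mathcal R_k(p)$ be the event that $\sigma$ is regular at all $(z,r)$ with $z\in B(p,A\rho_k)$ and $r\in[R_{k-10},A\rho_k]$.

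**8.5. Lemma.** *Under any Gibbs measure, the following hold with probability tending to one as $k_0\to\infty$, uniformly in $N$:*

(i) *$\|g^k_x\|_\infty\leq w_k/k$, for all $x$ and $k\geq k_0$,*

(ii) *every $p_{k-1}$ minimizes $X_k$ on $p_k+\rho_kG$ to within $\eta_0$,*

(iii) *$\mathcal R_k(p_k)$ holds for every point $p_k$ with $k_0\leq k<N$.*

*Proof.* The noise of level $k$ is independent of $W_k$. So (i) fails at that level with probability at most $C\rho_k^2\exp(-cR_k^{4-\alpha}/k^2)$. Item (ii) fails at level $k$ with probability at most $Ce^{-\eta_0k}$.

For (iii), fix $p$ and let $\Delta=B(p,MA\rho_k)$. Keep the white noise and the earlier points fixed, and change $\sigma$ inside $\Delta$. This changes $X_j$ by at most $C(\rho_k/\rho_j)^2$, for each $j>k$. The logarithm of the probability of any sequence of choices down to level $k$ thus changes by at most
$$C\sum_{j>k}j\,4^{k-j}\leq Ck.$$
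Consequently $\mathbf P(p_k=p\,|\,\sigma)$ changes by a factor at most $e^{Ck}$. Conditioning on the spins off $\Delta$ and using (5.5), we get
$$\mathbf P\big(p_k=p,\ \mathcal R_k(p)^c\big)\leq Ce^{Ck}\rho_k^3e^{-R_{k-10}}\,\mathbf P(p_k=p).$$
Sum over $p$. All three bounds are summable in $k$. $\square$

**8.6. Proposition.** *There are $C_0,c_0,c_2>0$ with the following property. Let $\mu$ be a Gibbs measure, let $k_0$ be large, and let $L$ be a sufficiently large power of two. Then one can choose $\lambda$ and at most $C_0$ starting points so that $(K^T,h^T)$ has a barrier around $B(0,L/2)$ with probability at least $c_2$.*

*Proof.* We build the curve from the largest scale downwards, and then check (7.2).

*The largest scale.* By (5.5), with probability at least $1/2$, the configuration is regular at every $(z,r)$ with $z\in B(0,AL)$ and $L^{\theta/2}\leq r\leq AL$. Assume this. Take $(t,\lambda)$ from (6.2.iii), applied to $\sigma^{0,L}$, and define $N$ by $\rho_N=\lambda L$.

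Place boundedly many points $z_l$ in cyclic order on the circle of radius $tL$, with consecutive ones at most $\rho_N$ apart. By (6.2.ii), $\sigma$ is flat at each $(z_l,\rho_N)$, with some function $d^l$. Choose $a_l$ within $\rho_N$ of $z_l$ such that $|d^l(a_l)|\geq\rho_N$.

We shall use the following consequence of (6.1). If $\sigma$ is flat with function $d$, if $(a,r)$ is in the range covered by that flatness, and if $m_r(a)$ has a coordinate at least $1-\eta_0$, then
$$|d(a)|\geq r/2,\tag{8.6.1}$$
and the sign of $d(a)$ determines the colour in question.

In particular $|d^l(a_{l+1})|\geq\rho_N/5$. If $d^l$ has the same sign at $a_l$ and $a_{l+1}$, join these points by a segment. Otherwise choose a starting point $p_N\in(\rho_N/100)\mathbf Z^2$ within $\rho_N/100$ of the zero of $d^l$ on that segment. Write $d_N=d^l$ and $a_N^\pm=p_N\pm\rho_N\nabla d_N$, and join each of $a_l,a_{l+1}$ to the point $a_N^\pm$ on its own side.

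The number of possible values of $\lambda$ and of the list of starting points is bounded independently of $L$. Hence one of them occurs with probability at least some constant $2c_2$. Use this deterministic choice in (8.2). For large $k_0$, with probability at least $c_2$, this choice occurs and the conclusions of (8.5) hold. We work on that event.

*The descent.* Follow one starting point. We claim that, for $k_0\leq k<N$, at most two colours are present at $(p_k,A\rho_k)$, and $\sigma$ is flat at $(p_k,\rho_k)$ with a function $d_k$ satisfying
$$|d_k(p_k)|\leq\rho_k/100.\tag{8.6.2}$$
The first assertion follows inductively from (6.2.i), beginning at $(z_l,A\rho_N)$. Flatness then follows from (6.2.ii).

Inequality (8.6.2) holds for $k=N$. Suppose it holds for $k$. By the choice of $G$, some candidate $z\in p_k+\rho_kG$ has all coordinates of $m_{\rho_{k-1}}(z)$ at most $1/2+2\eta_0$. By (8.1) and (8.5.i), at every candidate, $X_k$ differs from the largest coordinate of $m_{\rho_{k-1}}$ by $O(R_k/\rho_k+1/k)$, which is less than $\eta_0$.

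So, by (8.5.ii), all coordinates of $m_{\rho_{k-1}}(p_{k-1})$ are at most $1/2+5\eta_0$. Flatness gives
$$\Phi\big(|d_{k-1}(p_{k-1})|/\rho_{k-1}\big)\leq1/2+6\eta_0,$$
which proves (8.6.2) for $k-1$.

Put $a_k^\pm=p_k\pm\rho_k\nabla d_k$. Apply (8.6.1) with $r=0.9\rho_{k-1}$. It shows that the two points $a_{k-1}^\pm$ satisfy $|d_k|\geq\rho_k/5$, with opposite signs of $d_k$. Join each of them to the point $a_k^\pm$ on its own side, and put these two segments in $\Gamma_k$. Put the segments of the first step in $\Gamma_N$, and the segments $[a_{k_0}^+,a_{k_0}^-]$ in $\Gamma_{k_0}$.

We obtain a closed curve whose portion from $a_l$ to $a_{l+1}$ lies in $B(z_l,10\rho_N)$. It therefore avoids $B(0,L/2)$, winds once around it, and satisfies (7.2.i).

*The couplings.* Let $w\in\Gamma_k$, $w'\in B(w,\rho_k/32)$ and $j\geq k$. Along a descent one has $|p_j-p_k|\leq\rho_j/25$, for $k\leq j\leq N$. It follows in all cases that
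$$B(w',R_{j+1})\subseteq W_j.\tag{8.6.3}$$
Suppose that $w'\in[x,y]$. Every disc containing $x$ and $y$ contains $w'$. So (8.6.3) shows that all contributions to $K_{xy}$ with $r\geq R_k$ have been subtracted. The remaining ones vanish unless $|x-y|\leq2R_k$. This proves (7.2.ii).

*The fields.* Let $k>k_0$ and $w\in\Gamma_k$. The function $d$ used to draw the segment through $w$ satisfies $|d(w)|\geq\rho_k/5$. Thus one and the same colour $i$ is the only one present at $(z,\rho_k/16)$, for all $z\in B(w,\rho_k/16)$. Iterating (6.2.i), we find that $i$ is the only colour present at $(z,r)$ whenever
$$z\in B(w,\rho_k/16),\qquad R_{k-10}\leq r\leq\rho_k/32.\tag{8.6.4}$$

By (8.6.2), two colours are present at each $(p_{k-10},\rho_{k-10})$, if that level exists. So no such point, from any descent, lies in $B(w,\rho_k/16)$. The windows of levels $j\leq k-10$ lie within $3\rho_{k-10}$ of those points. Hence $h^j$ vanishes on $B(w,\rho_k/32)$ for these $j$.

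Let $x\in B(w,\rho_k/32)$ and $i'\neq i$. In the range (8.6.4), the $i$-th coordinate of $m_r(z)$ exceeds the $i'$-th by at least $1/2$. We use (8.1) to estimate the contributions of the levels $j>k-10$ to $h^T_x(i)-h^T_x(i')$.

- If $R_{j+1}\leq\rho_k/32$, the term $K^j\sigma$ contributes a nonnegative amount.
- For $j=k$ it contributes at least $w_k/3$, by (8.6.3).
- The remaining terms $K^j\sigma$ contribute at most $C\rho_k^{2-\alpha}=o(w_k)$ in absolute value.
- The noise contributes at most $Cw_k/k$ in absolute value, by (8.5.i).

For large $k_0$ the total is at least $w_k/4$. This proves (7.2.iii). $\square$

## 9. The Gibbs measures

**9.1. Theorem.** *If $2<\alpha\leq3$, every extremal Gibbs measure is translation invariant.*

*Proof.* Let $\mu$ be extremal. Fix $k_0$ large enough for (7.3) and (8.6), and let $L$ be a large power of two. With the choices provided by (8.6), let $P$ and $P'$ be the laws of $T$ when $\sigma$ has law $\mu$ and $\tau\mu$, respectively. By (8.4) and convexity, the relative entropy of $P$ with respect to $P'$ is at most a constant $C$. Therefore
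$$P\big(dP/dP'>e^t\big)\leq(C+1)/t\qquad(t>0).$$

Let $\mathcal S$ be the set of transcripts for which there is a barrier, so that $P(\mathcal S)\geq c_2$. Taking $t=2(C+1)/c_2$, we get
$$(P\wedge P')(\mathcal S)\geq\tfrac12c_2e^{-t}.$$

By (8.3), the two conditional laws of $\sigma$ given $T$ are Gibbs measures for the same Potts system. For $T\in\mathcal S$, their overlap on $B(0,L/2)$ is at least $c_1$, by (7.3). Consequently
$$O_{B(0,L/2)}(\mu,\tau\mu)\geq\tfrac12c_1c_2e^{-t}.$$
This bound does not depend on $L$, so $\mu=\tau\mu$ by (2.3). $\square$

We have arrived at our main result.

**9.2. Theorem.** *For every $q\geq2$ and $\alpha>2$ there is $\beta_0$ such that, for all $\beta\geq\beta_0$, the $q$-state Potts model on $\mathbf Z^2$ with couplings $\beta|x-y|^{-\alpha}$ has exactly $q$ extremal Gibbs measures. They are translation invariant, they are obtained from one another by permuting the colours, and every Gibbs measure is a convex combination of them.*

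*Proof.* Extremal Gibbs measures exist, and they are translation invariant by (4.3) and (9.1). By (3.3), each has a predominant colour, and there is at most one for each colour. Permuting the colours shows that there is exactly one for each. The last assertion is the extremal decomposition. $\square$

Any limit of finite volume measures, along volumes exhausting $\mathbf Z^2$, is a Gibbs measure. Compactness thus gives:

**9.3. Corollary.** *Let $\beta\geq\beta_0$, let $F$ be finite and let $\eta>0$. There is $L$ such that, for every finite $\Lambda\supseteq[-L,L]^2$ and every boundary condition $\xi$, the law of $\sigma_F$ under $\gamma_\Lambda(\cdot|\xi)$ is within $\eta$, in total variation, of its law under some convex combination of the $q$ extremal measures.*
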